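\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{attempt}{Attempt}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\tilde O}

\title{Locating the Barrier for\\ Dynamic Planar Shortest Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Abboud and Dahlgaard [FOCS'16] gave a conditional lower bound of $N^{1-o(1)}$ on the product of the update and query times for exact distances in a dynamic planar graph on $N$ nodes. Thus one of the operations needs $N^{1/2-o(1)}$ time. The best online algorithm, due to Fakcharoenphol and Rao [FOCS'01], needs $\Ot(N^{2/3})$ time, and no smaller exponent was known even on grids.

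We close this gap for grids whose edges point right and down. On them we achieve $\Ot(\sqrt N)$ time per operation, which is optimal under the OMv conjecture. For arbitrary planar digraphs under weight updates we achieve $\Ot(N^{67/101})$, the first exponent below $2/3$. We also strengthen the lower bound for unweighted planar digraphs: if one operation takes subpolynomial time, the other needs $N^{1-o(1)}$ time, where $N^{1/2-o(1)}$ was known.
\end{abstract}

\section{Introduction}

In the \emph{dynamic shortest paths} problem on planar graphs we are given a directed plane graph $G$ on $N$ nodes. Two kinds of operations then arrive online:
\begin{itemize}
\item An \emph{update} assigns a new weight to an edge. The weight may be $\infty$, so edges of the embedding can be removed and put back.
\item A \emph{query} names two nodes and asks for the current distance from the first to the second.
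\end{itemize}

Write $u$ and $q$ for the update and query times. Fakcharoenphol and Rao \cite{FR} obtained $u=\Ot(r)$ and $q=\Ot(N/\sqrt r)$ for any $r$, which balance at $\Ot(N^{2/3})$. Later work \cite{Klein,KMNS,GK} saved logarithmic factors and allowed more general updates, but the exponent did not move. In contrast, approximate distances in undirected planar graphs can be maintained in subpolynomial time \cite{FGPP}, and a static exact oracle can be built in almost linear time \cite{MP}.

On the hardness side, Abboud and Dahlgaard \cite{AD} proved that $q\cdot u\ge N^{1-o(1)}$, already for weight updates in grids. They assumed the APSP conjecture, which Alman and Vassilevska Williams \cite{AV} have recently refuted. The bound survives, since it also follows from the next conjecture \cite{AD}, and the refutation leaves this conjecture untouched.

\begin{conjecture}[OMv \cite{HKNS}]\label{omv}
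For no $\eps>0$ can a Boolean $n\times n$ matrix be multiplied by $n$ vectors, arriving online, in total time $O(n^{3-\eps})$ with error probability at most $1/3$.
\end{conjecture}

Das, Probst Gutenberg and Wulff-Nilsen \cite{DPW} matched the lower bound for $u\le q$ when the updates are known in advance, or when weights only decrease. They left the online problem open, including the question whether the boundary distances of a piece can be maintained in sublinear time. It thus remained possible that the lower bound could be raised to $N^{2/3}$, even on grids.

\subsection{Our Results}

A \emph{monotone grid} is a rectangular grid with every edge directed right or down. Our first result shows that on these graphs the bound of Abboud and Dahlgaard is optimal.

\begin{theorem}\label{grid}
Let $G$ be a monotone grid on $N$ nodes, and let $h$ be at most its shorter side. After $\Ot(N)$ preprocessing, we can support online updates in $\Ot(h)$ amortized time and queries in $\Ot(N/h)$ time.
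\end{theorem}

The lower bound holds on monotone grids as well (Theorem~\ref{lower}). So under OMv the complexity on square grids is $N^{1/2\pm o(1)}$, and the product $q\cdot u=\Ot(N)$ is optimal along the half $u\le q$ of the trade-off.

Next we improve the Fakcharoenphol--Rao trade-off on all planar graphs.

\begin{theorem}\label{planar}
Let $G$ be a plane digraph on $N$ nodes and let $r\le N$. After $\Ot(Nr^{8/17})$ preprocessing, we can support online updates in $\Ot(r^{67/68})$ amortized time and queries in $\Ot(N/\sqrt r)$ time. For $r=N^{68/101}$, both take $\Ot(N^{67/101})=O(N^{0.6634})$ time.
\end{theorem}

The gain in the exponent is small, but it rules out a lower bound of $N^{2/3-o(1)}$ and answers the question of \cite{DPW} about boundary distances. Both algorithms are randomized and correct with high probability.

Finally, we ask how much of the hardness is due to the weights. For unit weights, Abboud and Dahlgaard proved $q\cdot u\cdot\max(q,u)\ge N^{1-o(1)}$. In directed graphs we can replace the maximum by a minimum.

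\begin{theorem}\label{lower}
Assume Conjecture~\ref{omv}. Even with polynomial preprocessing, no algorithm has amortized times $u=O(N^\mu)$ and $q=O(N^\nu)$
\begin{enumerate}
\item[(a)] on monotone grids, if $\mu+\nu<1$;
\item[(b)] on planar acyclic digraphs with weights in $\{1,\infty\}$, if $\mu+\nu+\min(\mu,\nu)<1$.
\end{enumerate}
\end{theorem}

Part (a) is a small variation on \cite{AD}. Part (b) is tight at both ends, by breadth-first search and by rebuilding the oracle of \cite{MP} after each update.

We fall short of the statement one would most like, namely $\Ot(\sqrt N)$ time on all planar graphs. There the exponent now lies between $1/2$ and $67/101$. We also leave open the range $q<\sqrt N$ on grids, and updates that change the embedding.

\subsection{Techniques and relations to offline algorithms}

Following \cite{FR}, we cut the graph into pieces and keep the distances between the boundary nodes of each piece. Their matrices are Monge, and we store only the parts that are not of the form $f(x)+g(y)$. This is close to the \emph{core} of a Monge matrix \cite{GGK}. A weight decrease creates little new structure, which underlies the incremental algorithm of \cite{DPW}. A weight increase may expose a great deal, and this is the obstacle.

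On grids we recompute after every update, but memoize all subproblems by their content. Memoization is an old tool for dynamic computation \cite{PT}, and retaining outdated paths is central to the algorithm of Demetrescu and Italiano \cite{DI}. The new point is the analysis. An offline algorithm reaches every version of the graph by a few weight decreases, so all versions together contain few distinct subproblems. The online algorithm pays once for each of them and needs no knowledge of the future.

In a general planar graph a path may cross a separator many times, so a piece is no longer a product of its two halves. We glue the halves a few edges at a time, and build a data structure for each such step that handles weight increases. As in \cite{DI}, new structure is charged to destroyed structure. Decreases are then handled by reinserting the recently updated edges, a reduction due to \cite{DPW}.

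\section{Distance matrices}\label{sec:tools}

Weights are nonnegative integers bounded by a polynomial in $N$. We replace $\infty$ by a number $\Omega$ that exceeds every finite path length. We consider polynomially many operations. The correct answers do not depend on our random bits, so the operations may be chosen adaptively.

\begin{definition}
A matrix $D$ is \emph{Monge} if $D(x,y)+D(x',y')\le D(x,y')+D(x',y)$ whenever $x<x'$ and $y<y'$. It is \emph{flat} if $D(x,y)=f(x)+g(y)$ for some $f,g$.
\end{definition}

Write $D[I,J]$ for a submatrix. In a Monge matrix it is flat exactly when its four corners satisfy the inequality with equality. We use three standard facts.
\begin{itemize}
\item The distances between two disjoint intervals of a face form a Monge matrix, when one interval is ordered clockwise and the other counterclockwise \cite{FR}.
\item The row minima, or the row maxima, of an $s\times s$ Monge matrix can be found with $O(s)$ accesses (SMAWK \cite{SMAWK}).
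\item Suppose a digraph with nonnegative weights is a union of Monge matrices with $m$ rows and columns in total, and each entry is accessible in $\Ot(1)$ time. Then the distances from or to a node can be computed in $\Ot(m)$ time (FR-Dijkstra \cite{FR,KMNS}).
\end{itemize}

The next two propositions limit the influence of one edge. The first is well known.

\begin{proposition}\label{interval}
In a strongly connected plane digraph, fix nodes $p,p'$, a face and a number $c$. The positions $x$ on the face with $d(x,p)-d(x,p')\le c$ form a cyclic interval. So do the positions that have a shortest path to a given node through a given edge. The same holds with all directions reversed.
\end{proposition}
\begin{proof}
Let $\phi(x)=d(x,p)-d(x,p')$. Suppose $x_1,\dots,x_4$ are in cyclic order, with $\phi\le c$ at $x_1,x_3$ and $\phi>c$ at $x_2,x_4$. The shortest paths from $x_1,x_3$ to $p$ must meet those from $x_2,x_4$ to $p'$. But $\phi$ cannot increase along the former or decrease along the latter, a contradiction. For the second claim, let $p$ be the tail of the edge and $p'$ the given node.
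\end{proof}

For an edge $e$, let $\alpha(x)$ be the length of a shortest walk from $x$ that ends with $e$, and let $\beta(y)$ be the distance from the head of $e$ to $y$. A distance matrix satisfies $D(x,y)\le\alpha(x)+\beta(y)$. We call an entry \emph{tight} for $e$ if equality holds.

\begin{proposition}\label{few}
Let $D$ be a Monge distance matrix. If $(x,y)$ and $(x',y')$ are tight, with $x\le x'$ and $y\le y'$, then the rectangle they span is flat. Hence, if the rows are cut into $g$ intervals and the columns into $g'$, at most $2(g+g')$ cells are non-flat and contain a tight entry.
\end{proposition}
\begin{proof}
We have $D(x,y')+D(x',y)\le\alpha(x)+\alpha(x')+\beta(y)+\beta(y')=D(x,y)+D(x',y')$, so the Monge inequality is an equality. On each diagonal of cells, all cells between the first and the last one containing a tight entry are therefore flat.
\end{proof}

\begin{definition}\label{quad}
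The \emph{quadtree} of a Monge matrix has an internal node for each non-flat dyadic square. Its leaves are the maximal flat dyadic squares, and each leaf stores its first row and column.
\end{definition}

A quadtree gives access to any entry in logarithmic time.

\section{Optimal dynamic APSP in monotone grids}\label{sec:grid}

We may assume that $h$ is a power of two and pad the grid so that $h$ divides its sides. Add the reverse of every edge, with weight $0$. Place a \emph{port} at the middle of every edge, and give the weight of the edge to the half next to its tail. Then add the same large number to all weights. Every shortest path now has the fewest possible edges, so it is monotone in both coordinates. If $t$ was reachable from $s$, their distance changes by a known amount.

Cut the grid at ports into \emph{top pieces} of size $h\times h$. Bisect these recursively, alternating directions, down to single nodes. For each piece and each ordered pair of distinct sides, we keep the quadtree of the Monge matrix of distances between their ports. Let $m$ denote the side length of the piece at hand.

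A shortest path crosses the line between the two children at most once. So each matrix of the piece consists of at most four blocks, each of one of two types:
\begin{itemize}
\item a copy of a matrix of a child;
\item a product $C=A\oplus B$, that is, $C(x,y)=\min_c A(x,c)+B(c,y)$, where $A$ belongs to one child and $B$ to the other.
\end{itemize}

\begin{attempt}
After an update, rebuild just the non-flat squares that changed. This fails for two reasons. First, a new entry of $C$ is a minimum of $m$ terms. Second, a cheap edge can make a whole matrix flat, and toggling it exposes $\Theta(m^2)$ squares again and again. We fix the first problem by storing where the minima are attained, and the second by remembering old squares.\hfill$\Diamond$
\end{attempt}

\subsection{The data structure}

\paragraph{Thresholds.}
Fix a product $C=A\oplus B$. For a dyadic interval $K$ of middle indices, let $W_K(x,y)$ be the smallest $c\in K$ that minimizes $A(x,c)+B(c,y)$. We write $W$ when $K$ is the whole range. By the Monge property, $W_K$ is nondecreasing in both arguments.

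Let $t_K(x)$ be the number of columns $y$ for which $W_K(x,y)$ lies in the first half of $K$. These are the first $t_K(x)$ columns, and $t_K$ is nonincreasing. We store $t_K$ in a \emph{threshold tree}, whose internal nodes $(K,I)$ are the dyadic row intervals $I$ on which $t_K$ is not constant.

Given the trees of the proper subintervals of $K$, we can evaluate the minimum over either half of $K$ by descending through the subintervals. A binary search then finds any value $t_K(x)$ in $\Ot(1)$ time. Given all the trees, we can evaluate $W$ and $C$ in $\Ot(1)$ time.

\paragraph{Keys.}
Each internal node receives a \emph{key} that determines its subtree, and a \emph{cost}. Let $I=[x_1,x_2]$. Every key includes the name of its block, followed by the data below.
\begin{itemize}
\item A threshold node $(K,I)$ has key $(K,I,J,A[I,K],B[K,J])$, where $J=(t_K(x_2),t_K(x_1)]$. Its cost is $1$.
\item A non-flat square $I\times J$ of a product, with $J=[y_1,y_2]$, has key $(I,J,L,A[I,L],B[L,J])$, where $L=[W(x_1,y_1),W(x_2,y_2)]$. Its cost is $|I|$.
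\item A non-flat square of a copied block has its position and content as key. Its cost is $|I|$.
\end{itemize}
For one assignment of weights, the keys of a piece cost $O(m^2)$ in total. The keys of all pieces within a top piece therefore cost $\Ot(h^2)$.

We represent a submatrix in a key by the fingerprint $\sum\rho_x\sigma_yD(x,y)\bmod p$. Here $p$ is a sufficiently large prime of polynomial size, and $\rho_x,\sigma_y$ are random. Two different submatrices in the same position collide with probability at most $2/p$.

To compute fingerprints, every square stores the prefix sums of its weighted row sums and of its weighted column sums. A leaf $f(x)+g(y)$ also stores those of $\rho_xf(x)$ and $\sigma_yg(y)$. This takes time linear in the side of the square. The sum over a corner rectangle is then read along one root-to-leaf path, so any key is computed in $\Ot(1)$ time.

\paragraph{Updates.}
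Each top piece has a table that maps keys to subtrees. After an update we process the $O(\log h)$ pieces containing the edge, from small to large. For each product we rebuild all threshold trees, in order of increasing $|K|$. Then we rebuild the quadtrees.

Each tree is built from its root. At a node we first test whether it is a leaf, by evaluating its ends or corners. If it is not, we look up its key. On a hit we reuse the stored subtree. On a miss we build the children and add the node to the table. The $O(1)$ squares that straddle blocks are always rebuilt.

Charging each child to its parent, an update takes $\Ot(h)$ time plus $\Ot(1)$ times the cost of the keys it adds.

\subsection{Counting keys}

\begin{lemma}\label{decrease}
If the weight of one edge $e$ decreases, the keys that belong to the new weights but not to the old ones have total cost $\Ot(h)$.
\end{lemma}
\begin{proof}
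It suffices to prove a bound of $\Ot(m)$ for one block of a piece containing $e$. All notation refers to the new weights. Every entry that changed is tight for $e$. For a copied block the bound is therefore Proposition~\ref{few}, applied to each size of square. In a product only one of $A$ and $B$ changes.

\emph{Squares.} Suppose $A$ changes; the other case is symmetric. If $A[I,L]$ has no tight entry, then it is unchanged. The two corners of $I\times J$ then had the same minimizers before, since the other terms were no smaller. So the key is old.

Along a diagonal of squares, the intervals $I$ and $L$ both move forward. Consider the first and the last square on the diagonal whose $A[I,L]$ contains a tight entry. By Proposition~\ref{few}, every square between them has a flat $A[I,L]$, and hence is flat itself. So there are $O(m/s)$ new keys of side $s$, and they cost $O(m)$.

\emph{Threshold nodes when $A$ changes.} If $(K,I)$ is internal, then $A[I,K]$ is not flat. If its key is new, then $A[I,K]$ contains a tight entry. Proposition~\ref{few} gives $O(m)$ such nodes for each pair of sizes $|K|,|I|$.

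\emph{Threshold nodes when $B$ changes.} Fix the two sizes. For a given $K$, the internal nodes have disjoint nonempty intervals $J=(t_2,t_1]$. Let $Y_K$ be the set of columns with a tight entry in the rows $K$. By Proposition~\ref{interval}, $Y_K$ is a union of $O(|K|)$ intervals. Consider the columns in $[t_2,t_1+1]$.
\begin{itemize}
\item If none is in $Y_K$, the thresholds and the key are unchanged.
\item If some but not all are in $Y_K$, they include an end of one of the intervals of $Y_K$. This accounts for $O(|K|)$ nodes per $K$.
\item Suppose all are in $Y_K$. Except for at most one node per $K$, column $t_1+1$ exists. Then $B[K,\{t_1,t_1+1\}]$ contains a tight entry. It is not flat, because row $x_1$ has different minimizers in these two columns. Distinct nodes have distinct $t_1$. Applying Proposition~\ref{few} to odd and to even $t_1$ gives $O(m)$ such nodes over all $K$.
\end{itemize}
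Summing over the $O(\log^2m)$ pairs of sizes finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{grid}]
After every $h$ updates to a top piece, we clear its table and rebuild it in $\Ot(h^2)$ time. Let $G_0,\dots,G_h$ be its versions during one such epoch. Each key added to the table belongs to some $G_i$ and is added only once. So we must bound the cost of the union of their keys.

For a dyadic interval $\mathcal I$ of times, let $G_{\mathcal I}$ give every edge its maximum weight during $\mathcal I$. If $\mathcal I'$ is a half of $\mathcal I$, then $G_{\mathcal I'}$ arises from $G_{\mathcal I}$ by at most $|\mathcal I|$ weight decreases. All the $G_i$ are therefore reached from one graph by a tree of $O(h\log h)$ decreases. The keys of that graph cost $\Ot(h^2)$, and by Lemma~\ref{decrease} each decrease adds $\Ot(h)$. Thus an epoch takes $\Ot(h^2)$ time.

For a query $(s,t)$, start from the top pieces. Replace any piece containing $s$ or $t$ by its children, until $s$ and $t$ lie in single-node pieces. The resulting matrices have $O(N/h+h)=O(N/h)$ rows and columns, and they represent the shortest path. We run FR-Dijkstra on them.
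\end{proof}

\section{Dynamic APSP in all planar graphs}\label{sec:planar}

\subsection{Pieces}

By adding edges of weight $\Omega$, we make $G$ triangulated and biconnected, with both directions of every edge present. We use the decomposition of Klein, Mozes and Sommer \cite{KMS}. It is a binary tree of connected subgraphs, called pieces, with the following properties.
\begin{itemize}
\item Every piece has $O(1)$ \emph{holes}, that is, faces that are not faces of $G$. Leaves have constant size.
\item A piece with $n$ nodes is split along a simple cycle, which may pass through holes and has $O(\sqrt n)$ nodes. Sizes drop by a constant factor every three levels.
\item Some $O(N/r)$ pieces, our \emph{top pieces}, cover $G$. Each has $O(r)$ nodes and $O(\sqrt r)$ boundary nodes.
\end{itemize}

Working from the root, give each child its own copy of the nodes and edges of the cycle. Join the two copies of each node by a two-way \emph{link} of weight $0$. One copy of each edge keeps its weight, and the others get weight $\Omega$. This preserves distances, planarity, connectivity and holes, and siblings become disjoint. A \emph{port} of a subgraph is a position on one of its faces at which a link leaves it. A top piece has $\Ot(\sqrt r)$ ports.

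Let $b_Q$ be the total number of ports of the two children of a piece $Q$. This exceeds the number of ports of $Q$ by $O(\sqrt{|Q|})$. Each level within a top piece has $O(r)$ nodes. So the Euclidean norm of the vector of port counts grows by $O(\sqrt r)$ per level, and within a top piece
\begin{equation}\label{sum}
\sum_Q b_Q^2=\Ot(r).
\end{equation}

The links $e_1,\dots,e_k$ between the two children of $Q$ form a minimal cut, so they form a cycle in the dual of $Q$. Number them in this order. For $1\le j\le k$, let $Q^j$ consist of the two children and $e_1,\dots,e_j$. Deleting the other links from $Q$ merges a chain of faces into one. Hence the ports of $Q^j$ lie on $O(1)$ faces, and those of $e_{j+1},\dots,e_k$ lie on a single face.

We add small random positive terms to all weights. By the isolation lemma \cite{MVV}, shortest paths are then unique, with high probability, in all graphs we encounter.

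\subsection{Storing the distances}

Let $H$ be one of the graphs $Q^j$, with at most $b$ ports. Let $D$ be the matrix of distances from the ports on a face $f$ to those on a face $f'$. It need not be Monge, but it is close to Monge in the following standard sense.

\begin{proposition}\label{labels}
The ports can be ordered, and the entries given \emph{labels} with at most three values, monotone along rows and along columns, such that:
\begin{enumerate}
\item[(i)] a submatrix with a constant label is Monge;
\item[(ii)] if columns $y$ and $y'$ each have a constant label on a row interval $I$, then $D(\cdot,y)-D(\cdot,y')$ is monotone on $I$, and likewise with rows and columns exchanged.
\end{enumerate}
\end{proposition}
\begin{proof}
If $f=f'$, order the rows clockwise and the columns counterclockwise from a common starting point. Let the label say whether $x$ comes after $y$ clockwise. Both claims then concern disjoint intervals of the face.

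If $f\ne f'$, fix a simple dual path from $f$ to $f'$. Order both faces starting from it, in the same direction around the annulus between them. The label is the signed number of times the shortest path crosses the dual path. It tells at which copy of $y$ the path ends in the universal cover of the annulus.

Two lifted paths whose ends are in opposite orders on the two boundaries must meet. If they lead to the same port, then by uniqueness they end at the same copy of it. So the label is monotone and changes by at most one along a column, and similarly along a row. Exchanging the tails of two meeting paths gives (i) and (ii).
\end{proof}

Labels can be obtained together with distances. Each $Q$ has $O(1)$ points such that every face with ports, in every $Q^j$, contains one of them. Fix curves between these points. We carry the crossing numbers with the curves of $Q$ and of its ancestors as $O(\log N)$ lowest-order coordinates of the weights. Crossing numbers with two curves that have the same ends differ by a function of $x$ plus a function of $y$, which we precompute.

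We store $D$ as in Definition~\ref{quad}, except that a leaf must also have a constant label. The \emph{store} of $H$ consists of these quadtrees for all pairs of faces. Only $O(b/s)$ squares of side $s$ have a non-constant label. Hence the maximal squares with a constant label have total side $\Ot(b)$, and stores can be used in FR-Dijkstra. Applying Proposition~\ref{few} inside each of these squares gives:
\begin{quote}
$(*)$\quad For any edge $e$, only $\Ot(b/s)$ internal squares of side $s$ have a non-constant label or contain an entry tight for $e$.
\end{quote}

\begin{lemma}\label{store}
Suppose that with each update to an edge $e$ we are given its vectors $\alpha,\beta$, computed with the smaller of its old and new weights.
\begin{enumerate}
\item[(a)] A decrease can be handled in $\Ot(b)$ time, leaving the old store intact.
\item[(b)] Building the store and handling $T$ increases takes $\Ot(b^2+Tb)$ time and as many evaluations of current entries.
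\end{enumerate}
\end{lemma}
\begin{proof}
Call an entry \emph{affected} if $\alpha(x)+\beta(y)$ is at most its old value. Other entries do not change. We descend from the root. If a square had a constant label and SMAWK finds no affected entry in it, we keep its old representation. Otherwise we evaluate its corners, and either write a new leaf or descend. A visited square of side $s$ costs $\Ot(s)$. We descend only from squares that are now internal and that had a non-constant label or an affected entry.

For (a), a new entry is the minimum of the old one and $\alpha(x)+\beta(y)$. Affected entries are tight in the new matrix. So $(*)$, applied to the old and the new matrix, bounds the number of descents.

For (b), affected entries are tight in the old matrix. Descents from squares that were already internal are bounded by $(*)$. So is the number of squares that stop being internal. There are $O(b^2/s^2)$ squares of side $s$, so squares of that side become internal $\Ot(b^2/s^2+Tb/s)$ times in all. Multiply by $s$ and sum over $s$.
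\end{proof}

\subsection{Adding a few links}

We now provide the evaluations. If we add $w$ links to $H$, a new distance is a minimum over $\Theta(w)$ ports. The next lemma computes it polynomially faster.

\begin{lemma}\label{step}
Let $\kappa=\lfloor b^{1/17}\rfloor$, and let $H'$ be $H$ together with at most $\kappa^5$ of its next links. Suppose the store of $H$ is kept current. Over $T$ weight increases, $R$ online requests for distances between ports of $H'$ can be answered in total time $\Ot(\kappa^4(R+Tb)+b\kappa^8)$.
\end{lemma}
\begin{proof}
Fix two faces of $H'$, and call their ports \emph{rows} and \emph{columns}. Each of these two sets lies on one face of $H$, and we order it as in $H$. Let $U$ be the set of at most $2\kappa^5$ ports of $H$ that belong to the new links. It too lies on one face of $H$. For $u,v\in U$ put
\begin{gather*}
A(x,u)=d_H(x,u),\qquad \tau(u,v)=d_{H'}(u,v),\qquad B(v,y)=d_H(v,y),\\
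P(x,v)=\min_u A(x,u)+\tau(u,v)=d_{H'}(x,v).
\end{gather*}
Then $d_{H'}(x,y)$ is the smaller of $d_H(x,y)$ and
\[
E(x,y)=\min_{v\in U}P(x,v)+B(v,y),
\]
so we have to evaluate $E$. By a \emph{version} we mean the period between two updates.

\paragraph{Envelopes.}
In each row of $A$, the entries with a given label form an interval of $U$, whose ends are monotone in the row. Cut these into dyadic intervals. This splits $A$ into Monge rectangles, with every row and every column in $O(\log|U|)$ of them.

Let $\gamma$ be a vector on a set $U'\subseteq U$. Within a rectangle, each $u$ minimizes $A(x,u)+\gamma(u)$ on an interval of rows. These intervals are found with a stack and binary search. So in $\Ot(|U'|)$ time we can build an \emph{envelope}, which returns $\min_{u\in U'}A(x,u)+\gamma(u)$ and its first minimizer for any $x$ in $\Ot(1)$ time. The same holds for $B$.

In each version we compute $\tau$ by Floyd--Warshall in $\Ot(\kappa^{15})$ time. One envelope per port of $U$ then gives $\Ot(1)$-time access to $P$, and symmetrically to $d_{H'}(u,y)$. With one more envelope, in $\Ot(\kappa^5)$ time, we can \emph{solve} a row or column for the current version. This means obtaining $\Ot(1)$-time access to all its entries of $E$.

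\paragraph{Blocks and classes.}
Cut the rows and the columns into \emph{blocks} of $\kappa^6$ consecutive ports. Cut $U$ into $O(\kappa^4)$ \emph{groups} of $\kappa$ consecutive ports.

For a row block $I$, put $v$ and $v'$ in the same \emph{class} if $P(\cdot,v)-P(\cdot,v')$ is constant on $I$. A class is \emph{big} if it has at least $\kappa$ members, and \emph{small} otherwise.

A column block is \emph{regular} if every row of $B$ has a constant label on it. A row block is \emph{regular} if two conditions hold: every column of $A$ has a constant label on it, and for each $v$ the first minimizer $u$ in $P(x,v)$ is the same at both ends of the block. By Proposition~\ref{labels}(ii), this $u$ is then a minimizer throughout the block, and the differences $P(\cdot,v)-P(\cdot,v')$ are monotone on it.

Thus the classes of a regular row block can be read off its two ends. Likewise, the ends of a regular column block $J$ tell us for which groups $K$ the matrix $B[K,J]$ is flat.

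There are $O(\kappa^{10})$ irregular blocks. Indeed, the labels change $O(|U|)$ times in all. For a fixed $v$, Proposition~\ref{interval} shows that the sequence of first minimizers has no subsequence $u,u',u,u'$, so it changes at most $2|U|$ times.

In each version we build the following envelopes.
\begin{itemize}
\item For each big class of each regular row block, with first row $x_1$, we build the envelope of $B$ with $\gamma(v)=P(x_1,v)$ on the class.
\item For each regular column block $J$, with first column $y_1$, and each group $K$ with $B[K,J]$ flat, we build the envelope of $A$ with $\gamma(u)=\min_{v\in K}\tau(u,v)+B(v,y_1)$.
\end{itemize}
Up to a known shift, each returns the minimum of $P(x,v)+B(v,y)$ over its class or group, whenever the row or column lies in its block. They take $\Ot(\kappa^{10})$ time per block, so $\Ot(b\kappa^4)$ in all.

\paragraph{Snapshots.}
At the start, and at certain later moments, we take a \emph{snapshot} in $\Ot(b\kappa^5)$ time. It contains copies of $P$ and $B$. For each regular row block $I$, it records the union $S_I$ of its small classes. For each row $x\in I$ and each group $K$, it contains the envelope of the copy of $B$ with $\gamma(v)=P(x,v)$ on $S_I\cap K$.

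In each version we solve all rows and columns of the blocks that are irregular now or were irregular at the last snapshot. This costs $\Ot(\kappa^{10}\cdot\kappa^6\cdot\kappa^5)=\Ot(b\kappa^4)$.

\paragraph{Answering a request.}
If neither $x\in I$ nor $y\in J$ is solved, we take the minimum of the following values.
\begin{enumerate}
\item Query the envelope of each big class of $I$.
\item Evaluate directly each $v\notin S_I$ that is now in a small class. Each is a \emph{row failure}.
\item For each group $K$ with $B[K,J]$ flat, query its envelope.
\item For each other group $K$ that meets $S_I$, look up the snapshot's minimizer $v$ over $S_I\cap K$. If $P(x,v)$ and $B(v,y)$ are unchanged, then $v$ is still a minimizer, since all other terms can only have grown. Otherwise scan $K$. This is a \emph{row failure} if $P(x,v)$ has changed, and a \emph{column failure} if not.
\end{enumerate}
Every $v\in U$ is covered, so the result is $E(x,y)$.

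If a request has more than $\kappa^3$ row failures, we abandon it and solve row $x$ instead. Columns are treated in the same way. Apart from this solving, a request takes $\Ot(\kappa^4)$ time.

Once $b/\kappa$ rows and columns have been solved in this way during one version, we take a new snapshot. No more failures occur in that version. So solving costs $\Ot(b\kappa^4)$ per version, and it remains to count the snapshots.

\paragraph{Counting snapshots.}
Just before a new snapshot, \emph{mark} the following pairs, where $I$ ranges over the row blocks that were regular at the last snapshot:
\begin{enumerate}
\item[(M1)] $(I,v)$, if $v\in S_I$ and $P(\cdot,v)$ has changed on $I$ since the last snapshot;
\item[(M2)] $(I,v)$, if $v\notin S_I$ and $v$ is now in a small class of $I$;
\item[(M3)] $(J,K)$, if $B[K,J]$ is not flat and has changed since the last snapshot.
\end{enumerate}
The failures of a request correspond to distinct marks. At least $b/\kappa^7$ blocks contain an abandoned row or column. So each new snapshot sees at least $b/\kappa^4$ marks.

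Consider an increase of an edge $e$. Say that $v$ is \emph{hit} in row $x$ if the old shortest path from $x$ to $v$ in $H'$ uses $e$. Say that it is hit in column $y$ if the old shortest path from $v$ to $y$ in $H$ uses $e$. Only hit entries change.

A block is \emph{split} if some $v$ is hit in only part of it. By Proposition~\ref{interval}, an update splits $O(\kappa^5)$ blocks. We allow $O(\kappa^5)$ extra for each of them in every count below, so $O(\kappa^{10})$ per update. Now fix a block and consider the updates that do not split it. In a row block, the hit ports all lie in one class before the update.

\emph{Marks (M1).} Charge the mark to the first change after the snapshot. Unchanged members of $S_I$ that share a class already shared a small class at the snapshot. So an update is charged fewer than $\kappa$ times.

\emph{Marks (M2).} Charge the mark to a move of $v$ from a big class to a small one. Let $\Phi=\sum_C\min(|C|,\kappa)\le2\kappa^5$, summed over the classes $C$ of the block. View an update as first removing the hit ports from their class, and then inserting them into their new classes. The removal lowers $\Phi$ by at most $\kappa$, and it moves fewer than $\kappa$ unhit ports into a small class. The insertions never lower $\Phi$, and each hit port that ends in a small class raises it by one. So there are $O(\kappa^5+\kappa T)$ moves in all.

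\emph{Marks (M3).} The hit ports form a cyclic interval of $U$, by Proposition~\ref{interval}. A group that is entirely hit was flat before the update. So an update changes at most two non-flat groups. A group turns from flat to non-flat at most once more often than it turns back, so this happens $O(\kappa^4+T)$ times in all. The last change to a marked group is of one of these two kinds, and we charge the mark to it.

There are $O(b/\kappa^6)$ blocks, so the total number of marks is
\[
O\big((b/\kappa^6)(\kappa^5+\kappa T)+\kappa^{10}T\big)=O(b/\kappa+Tb/\kappa^5).
\]
Hence there are $O(\kappa^3+T/\kappa)$ snapshots, and they cost $\Ot(b\kappa^8+Tb\kappa^4)$.
\end{proof}

\subsection{Trade-offs}

\begin{proof}[Proof of Theorem~\ref{planar}]
We first handle $T$ increases in one top piece. For each non-leaf piece $Q$ in it, let $b=b_Q$ and define $\kappa$ as above. We keep stores for $Q^1,Q^{1+\kappa^5},Q^{1+2\kappa^5},\dots,Q$, each maintained by Lemma~\ref{store}(b). Entries for $Q^1$ are read from the stores of the children. Entries for each later graph come from Lemma~\ref{step}, applied to the previous one. Leaves are handled directly.

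An update concerns the $O(\log r)$ pieces that contain the edge. Before changing anything, we compute the vectors $\alpha,\beta$ for each of their graphs by FR-Dijkstra. A run uses the leaf containing the edge, the stores of the siblings on the way up, and the links that are present. It takes $\Ot(\sqrt r)$ time. We then update the stores in order, from small pieces to large.

A piece that receives $T_Q$ increases has $O(1+b/\kappa^5)$ stores. Each takes $\Ot(\kappa^4(b^2+T_Qb)+T_Q\sqrt r)$ time. Since $b=\Ot(\sqrt r)$, the piece costs $\Ot(b^{3-1/17}+T_Q\,r^{33/34})$. By \eqref{sum}, the whole top piece costs
\[
\Ot(r^{25/17}+T\,r^{33/34}),
\]
including its construction.

For general updates, we run this structure on a \emph{base} copy of the top piece, in which each updated edge is raised to weight $\Omega$. After every update we start from the base stores and lower the updated edges, one at a time, to their current weights. For this we apply Lemma~\ref{store}(a) to the final store of each piece containing the edge, again obtaining $\alpha,\beta$ by FR-Dijkstra. This takes $\Ot(\sqrt r)$ time per edge and leaves the base intact.

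After $T=\lceil r^{33/68}\rceil$ updates we rebuild the top piece with its current weights. The amortized update time is
\[
\Ot\big(r^{25/17}/T+r^{33/34}+T\sqrt r\big)=\Ot(r^{67/68}).
\]
The first $\Ot(r^{25/17})$ term of each top piece is charged to preprocessing, which thus takes $\Ot(Nr^{8/17})$ time.

For a query $(s,t)$, we expand the pieces containing a copy of $s$ and a copy of $t$ down to leaves, as in Section~\ref{sec:grid}. We then run FR-Dijkstra on the current stores and the links between them, in $\Ot(N/\sqrt r)$ time.
\end{proof}

\section{Hardness in monotone and unweighted graphs}\label{sec:lower}

We use the following consequence of Conjecture~\ref{omv}, proved in \cite{HKNS}. Let $M$ be a Boolean $a\times b$ matrix, with $a$ and $b$ polynomially related. Even after polynomial preprocessing, the products $x^TMy$ for a polynomially long online sequence of pairs $(x,y)$ cannot be computed in amortized time $O((ab)^{1-\eps})$.

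Our reduction adapts the double grid of \cite{AD}. We flip its second half, so that all edges can point right or down. We then use potentials to make the weights depend on the smaller dimension only.

\begin{proof}[Proof of Theorem~\ref{lower}]
Take a monotone grid with rows $0,\dots,a$ and columns $1,\dots,2b$. Let $\pi(c)=\min(c,2b+1-c)$. Put $x_0=0$, and put $M_{i,c}=0$ if $i=0$ or $c>b$. The weights are as follows.
\begin{itemize}
\item The vertical edge entering $(i,c)$ has weight $2\pi(c)+M_{i-1,c}-M_{i,c}$.
\item The edge from $(i,b)$ to $(i,b+1)$ has weight $2-x_i$.
\item All other horizontal edges have weight $1$.
\end{itemize}

For $j\le b$, consider the paths from $(0,j)$ to $(a,2b+1-j)$ that cross the middle in row $i$. In each half of the grid, vertical weights do not decrease toward the middle. So a best such path descends to row $i$ in column $j$, paying $2ji-M_{i,j}$. It descends the rest of the way in column $2b+1-j$, paying $2j(a-i)$. The distance is therefore
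\[
2ja+(2b+1-2j)+\min_i\,(1-x_i-M_{i,j}).
\]
The minimum is $-1$ exactly when $x_i=M_{i,j}=1$ for some $i$. Thus $a$ updates and $b$ queries determine $x^TMy$.

The weights lie in $[1,2b+1]$. If $a<b$, let $\phi(i,c)=2i\pi(c)$, and add $\phi(p)-\phi(p')+2a$ to the weight of each edge $(p,p')$. All paths between two given nodes have equally many edges, so distances shift by known amounts. The new weights lie in $[1,4a+2]$. In either case the weights are $O(\min(a,b))$.

For (b), replace each edge by a path of unit edges of the same length. A middle edge becomes two parallel paths whose lengths differ by one, and an update removes or restores an edge of the shorter path. The graph has $O(ab\min(a,b))$ nodes.

Finally, take $a=N^{\nu'}$ and $b=N^{\mu'}$ with $\nu'>\nu$ and $\mu'>\mu$. For (a) choose $\mu'+\nu'=1$, and for (b) choose $\mu'+\nu'+\min(\mu',\nu')=1$. The graph then has $O(N)$ nodes. Each pair of vectors takes $O(aN^\mu+bN^\nu)=O((ab)^{1-\eps})$ amortized time for some $\eps>0$, contradicting Conjecture~\ref{omv}.
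\end{proof}

\end{document}
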